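\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Max}{\mathrm{Max}}
\newcommand{\Min}{\mathrm{Min}}

\title{Explicit Shelah--Spencer graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Large Paley graphs satisfy every first-order sentence that holds in almost all graphs. We construct a counterpart for the sparse random graph $G(n,n^{-\alpha})$, where $\alpha\in(0,1)$ is irrational. Our graphs are given by a closed formula over a finite field, and adjacency is decidable in time polylogarithmic in $n$. They satisfy the almost sure theory of Shelah and Spencer. Moreover, every term of the real-valued logic of Benedikt and Zhukovskii has asymptotically the same value on them as on the random graph. The proof combines an induction over terms with a general theorem that turns concentration for random polynomials into estimates for one explicit polynomial. We also obtain explicit threshold graphs and panchromatic graphs, for which Bukh, Karthik and Narayanan gave randomised constructions.
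\end{abstract}

\section{Introduction}

A sequence of $n$-vertex graphs is \emph{explicit} if a deterministic algorithm, given $n$ and two vertices, decides adjacency in time $(\log n)^{O(1)}$. This paper asks for explicit graphs that logic cannot tell apart from the binomial random graph $G(n,p)$. First-order (FO) logic has a zero-one law for $G(n,p)$ when $p$ is constant~\cite{Fagin,Glebskii} and, by a theorem of Shelah and Spencer~\cite{SS}, when $p=n^{-\alpha}$ with $\alpha\in(0,1)$ irrational. Explicit examples are well understood in the dense case:
\begin{itemize}
\item every FO sentence that is almost surely true in $G(n,1/2)$ holds in all large Paley graphs~\cite{BEH,BT};
\item for smaller $p$, explicit graphs imitate $G(n,p)$ up to a quantifier depth somewhat below $\log n/\log(1/p)$~\cite{NNT}.
\end{itemize}
At $p=n^{-\alpha}$ the latter depth is bounded. To our knowledge, no deterministic construction of graphs satisfying the Shelah--Spencer theory was known for any $\alpha$, even with time polynomial in $n$. Such graphs must avoid every small dense subgraph, while \emph{every} tuple of vertices has every small sparse extension. The symmetry of Paley graphs is not available either. For example, when $\alpha>2/3$, some vertices must lie in triangles and others must not.

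We solve this problem for all irrational $\alpha\in(0,1)$. The graph $\Gamma(n,p)$ of Definition~\ref{def:gamma} joins two vertices when the value of one explicit symmetric polynomial map, read as an integer, is below a threshold. We prove that it imitates $G(n,p)$ not only for FO sentences, but for all terms in the real-valued logic of Benedikt and Zhukovskii~\cite{BZ}, which has summation, maximum and minimum (Theorem~\ref{th:main}). So subgraph counts, extreme extension counts and arbitrarily nested statistics of this kind all have their random asymptotics in one explicit graph.

Our starting point is the method of~\cite{BZ}. There, an induction over terms shows that the value of a term at a tuple is determined, up to a factor $1+o(1)$, by a bounded closure of the tuple. It is driven by extension counts that fail with probability smaller than any power of $n$. We use both ingredients. The induction becomes a deterministic statement, which reduces the problem to extension counts. The strong tail bounds show that a random polynomial has the right counts for all roots at once. We prove that such a property passes to a polynomial with explicit coefficients (Theorem~\ref{th:transfer}). The same theorem makes explicit the two kinds of graphs sampled in~\cite{BKN}.

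\paragraph{Organisation.} Section~\ref{sec:prelim} defines the logic and states the results we quote. Section~\ref{sec:related} surveys earlier work. Section~\ref{sec:generic} proves the transfer theorem. Section~\ref{sec:sparse} contains the construction and the main result, and Section~\ref{sec:pan} treats panchromatic graphs. Section~\ref{sec:comparison} compares our results with earlier ones, and Section~\ref{sec:discussion} lists limitations and questions.

\paragraph{Notation and conventions.} We write $[n]=\{0,\dots,n-1\}$. Logarithms are binary, and $\log^*$ is the iterated logarithm. For non-negative sequences, $x_n\sim y_n$ means that $|x_n-y_n|\le\varepsilon_ny_n$ for all large $n$, where $\varepsilon_n\to0$. In particular, the two sequences eventually vanish at the same $n$. ``W.h.p.'' means with probability tending to $1$. A function of $\ell$ is \emph{elementary} if it is bounded by a tower of twos of fixed height with $\ell$ on top. The letters $q$ and $Q$ denote powers of $2$.

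\section{Preliminaries}\label{sec:prelim}

Throughout, $\alpha\in(0,1)$ is irrational, $p=p(n)=n^{-\alpha+o(1)}$, and $\G_n$ has distribution $G(n,p)$.

\paragraph{Graphs.} For a set $Y$ of vertices of a graph, let $e(Y)$ be the number of edges inside $Y$. Put $\delta(Y)=|Y|-\alpha e(Y)$, and $\delta(Y/C)=\delta(Y)-\delta(C)$ for $C\subseteq Y$. Irrationality gives $\delta(Y/C)\ne0$ whenever $C\subsetneq Y$. Counting edges gives
\begin{equation}\label{eq:submod}
\delta(Y\cup Z\,/\,Z)\le\delta(Y\,/\,Y\cap Z).
\end{equation}
Inside $\delta$ we identify a graph with its vertex set.

\begin{definition}[Rooted graphs and extensions]
A \emph{rooted graph} $(A,B)$ is a graph $B$ with a possibly empty set $A\subsetneq V(B)$ of roots. Vertices outside $A$, and edges not contained in $A$, are \emph{new}. If there are $v$ new vertices and $e$ new edges, we put
\[
\mu(A,B)=n^vp^e=n^{\delta(B/A)+o(1)}.
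\]
The rooted graph is \emph{sparse} if $\delta(S/A)>0$ for all $A\subsetneq S\subseteq V(B)$. An \emph{extension} of an injection $\iota:A\to V(G)$ is an injection $V(B)\to V(G)$ that agrees with $\iota$ on $A$ and maps new edges to edges.
\end{definition}

\begin{definition}[Typical sequences]
A sequence of $n$-vertex graphs $G_n$ is \emph{typical} if:
\begin{itemize}
\item[(T1)] no graph $H$ with $\delta(H)<0$ is a subgraph of infinitely many $G_n$;
\item[(T2)] for every sparse $(A,B)$, each injection $A\to V(G_n)$ has $(1+o(1))\mu(A,B)$ extensions, uniformly over the injections.
\end{itemize}
\end{definition}

\paragraph{A real-valued logic.} We use the language of~\cite{BZ}, with connectives described by the one property that we need.

\begin{definition}[Terms]
A \emph{connective} is a function $f:\mathbb{R}_{\ge0}^k\to\mathbb{R}_{\ge0}$ such that $f(x_n)\sim f(y_n)$ whenever $x_n\sim y_n$ in every coordinate. The \emph{atomic terms} are the non-negative constants and the indicators of adjacency and equality of two vertex variables. \emph{Terms} are built from these by connectives and by the aggregates $\Sigma_y$, $\Max_y$, $\Min_y$, where $y$ ranges over all vertices. The value of a closed term $\tau$ on $G$ is written $\tau(G)$.
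\end{definition}

Sums, products, maxima, the indicator of $x=0$, and $1/x$ (with $1/0=0$) are connectives. Hence averages and the truth values of FO sentences are terms. The relative Lipschitz functions of~\cite{BZ} are also connectives. Indeed, on the vectors with any given support, such a function either vanishes or is positive and satisfies $\frac{|f(x)-f(y)|}{f(x)+f(y)}=O\bigl(\frac{\|x-y\|}{\|x+y\|}\bigr)$.

\paragraph{Algebraic background.} Closed sets are Zariski closed subsets of affine space over an algebraically closed field of characteristic $2$. The degree of a closed set is the sum of the degrees of its irreducible components. The empty set has dimension $-1$.

\begin{fact}[Degree bounds \cite{Heintz,CM}]\label{fact:bezout}
We have $\deg(Y\cap Y')\le\deg Y\cdot\deg Y'$. An irreducible closed set of degree $R$ is the zero set of polynomials of degree at most $R$. A closed set of dimension $d$ and degree $R$ has at most $Rq^d$ points with coordinates in $\F_q$.
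\end{fact}

\begin{fact}[Explicit Lang--Weil estimate \cite{CM}]\label{fact:LW}
Let $Y$ be absolutely irreducible and defined over $\F_q$, of dimension $d\ge1$ and degree $R$. If $q>2(d+1)R^2$, then
\[
\bigl||Y(\F_q)|-q^d\bigr|\le(R-1)(R-2)q^{d-1/2}+5R^{13/3}q^{d-1}.
\]
\end{fact}

\begin{fact}[Quantifier elimination \cite{Heintz}]\label{fact:QE}
Over algebraically closed fields of characteristic $2$, every FO formula of length $\ell$ in the language of rings is equivalent to a Boolean combination of polynomial equations over $\F_2$ whose degrees are bounded by an elementary function of $\ell$.
\end{fact}

We also use \emph{interpolation}: a uniformly random polynomial over $\F_q$ of degree at most $D$ takes independent uniform values at any $D+1$ distinct points. This holds because a product of $D$ affine functions can vanish at $D$ of the points and not at the remaining one.

\section{Related work}\label{sec:related}

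Explicit structures with extension properties go back to Graham and Spencer~\cite{GS}. For dense graphs, see~\cite{BEH,BT} and the combinatorial construction of Blass and Rossman~\cite{BR}. The closest work to our main result is that of Naor, Nussboim and Tromer~\cite{NNT}, whose depth bound grows only when $p=n^{-o(1)}$.

The function $\delta$, closures, and extension counts for $G(n,p)$ come from Shelah and Spencer~\cite{SS,Spencer}. The approximation of real-valued terms by functions of closure types is due to Benedikt and Zhukovskii~\cite{BZ}. Our Lemma~\ref{lem:terms} is a deterministic form of their inductive lemma, and its proof follows their scheme. The tail bound in Lemma~\ref{lem:tail} is a standard moment computation. The new steps are the transfer theorem and the construction.

Graphs defined by generic or random polynomials were introduced for Tur\'an problems by Blagojevi\'c, Bukh and Karasev~\cite{BBK} and by Bukh~\cite{Bukh}, and were developed in~\cite{BC,BKN}. The use of bounded independence together with the Lang--Weil estimate comes from that line of work. Applebaum and Kachlon~\cite{AK} use an algebraic distribution to sample hypergraphs without small dense subgraphs. Explicit algebraic graphs avoiding particular subgraphs include norm graphs~\cite{KRS} and recent Ramsey graphs~\cite{Verbeken}. Replacing algebraically independent elements by a rapidly growing sequence of powers is a familiar device in algebraic complexity; see, for instance,~\cite{Koiran}.

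\section{Generic coefficients}\label{sec:generic}

In this section we show that an estimate on numbers of solutions, valid for most coefficient vectors and all values of the parameters, holds for one explicit coefficient vector.

\begin{definition}[Families]
Let $c,u,x$ be tuples of $N\ge1$, $L\ge0$ and $w\ge1$ variables, called \emph{coefficients}, \emph{parameters} and \emph{unknowns}. A \emph{family} consists of finitely many polynomials $f_i,g_i\in\F_2[c,u,x]$ and $h_i\in\F_2[u]$. A value of $u$ is \emph{admissible} if some $h_i(u)\ne0$. The \emph{fibre} $X_{c,u}$ is the set of $x$, over an algebraic closure, at which all $f_i$ vanish and some $g_i$ does not. The family has \emph{size at most $\ell$} if $N$, $L$, $w$, the number of polynomials and their degrees are at most $\ell$.
\end{definition}

The $g_i$ or $h_i$ can express that several vectors are distinct: take all products that contain one coordinate difference for each pair of vectors. The \emph{top components} of a fibre are the irreducible components of maximum dimension of its closure.

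\begin{definition}[The explicit point]
Let $q=2^m$, let $\theta$ generate the field $\F_q$ over $\F_2$, and let $\Delta=\lfloor m^{1/N}\rfloor$. The \emph{explicit point} of $\F_q^N$ is
\[
c^*=\bigl(\theta,\theta^{\Delta},\theta^{\Delta^2},\dots,\theta^{\Delta^{N-1}}\bigr).
\]
\end{definition}

No non-zero polynomial over $\F_2$ of degree less than $\Delta$ vanishes at $c^*$. Indeed, substituting these powers gives a non-zero polynomial in $\theta$ of degree less than $\Delta^N\le m$.

\begin{theorem}[Concentration transfers to the explicit point]\label{th:transfer}
There is an elementary function $T$ with the following property. Fix a family of size at most $\ell$ and an integer $d$. Let $q=2^m$ with $m\ge T(\ell)$. Let $\mathbf c$ be uniform in $\F_Q^N$, where $Q\to\infty$ while the family stays fixed.
\begin{itemize}
\item[(a)] Let $d\ge-1$. Suppose that w.h.p.\ $|X_{\mathbf c,u}(\F_Q)|\le Q^{d+1/2}$ for all admissible $u\in\F_Q^L$. Then $\dim X_{c^*,u}\le d$ for all admissible $u\in\F_q^L$.
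\item[(b)] Let $d\ge1$. Suppose that w.h.p.\ $\frac12Q^d\le|X_{\mathbf c,u}(\F_Q)|\le\frac32Q^d$ for all admissible $u\in\F_Q^L$. Then, for all admissible $u\in\F_q^L$,
\[
\bigl||X_{c^*,u}(\F_q)|-q^d\bigr|\le q^{d-1/3}.
\]
\end{itemize}
\end{theorem}

The hypotheses need no rate of convergence, which will let us use families that grow with $n$. We need two claims about a family of size at most $\ell$, where we may assume $\ell\ge2$.

\begin{claim}\label{cl:count}
Let $q$ exceed a suitable elementary function of $\ell$, and let $c,u$ have coordinates in $\F_q$. Suppose that $X_{c,u}$ has dimension $d\ge0$ and $j$ top components, all defined over $\F_q$. Then $\bigl||X_{c,u}(\F_q)|-jq^d\bigr|\le q^{d-1/3}$. If $j=1$, the top component is automatically defined over $\F_q$.
\end{claim}

\begin{proof}
For $d=0$ the count is exactly $j$, so let $d\ge1$. The components of the closure of $X_{c,u}$ are among those of the zero set of the $f_i$, so their degrees sum to at most $\ell^\ell$. For each top component $Y$, choose some $g_i$ that does not vanish on $Y$. Let $E$ be the union of the sets $Y\cap\{g_i=0\}$, the pairwise intersections of top components, and the components of smaller dimension. Outside $E$, the fibre is the disjoint union of the top components. By Fact~\ref{fact:bezout}, $E$ has at most $3\ell^{2\ell}q^{d-1}$ rational points. Fact~\ref{fact:LW} now gives a total error of $\ell^{O(\ell)}q^{d-1/2}$. Finally, Frobenius permutes the top components, so it fixes a unique one.
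\end{proof}

\begin{claim}\label{cl:definable}
Over algebraically closed fields, the conditions ``$\dim X_{c,u}\le d$'' and ``$X_{c,u}$ has dimension $d$ and one top component'' are expressed by formulas of length elementary in $\ell$.
\end{claim}

\begin{proof}
A constructible subset of affine $k$-space is dense if and only if some $k+1$ of its translates cover the space. Indeed, if it is dense, then intersecting successive general translates of its complement lowers the dimension at each step. The converse holds since the space is irreducible. A constructible set has dimension at least $k$ if and only if its projection to some $k$ coordinates is dense. This expresses dimension.

Suppose that $\dim X_{c,u}=d$. By Fact~\ref{fact:bezout}, there are two or more top components if and only if, for some polynomial $f$ of degree at most $\ell^\ell$, both $X_{c,u}\cap\{f=0\}$ and $X_{c,u}\cap\{f\ne0\}$ have dimension $d$. We quantify over the at most $(\ell^\ell+1)^\ell$ coefficients of $f$.
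\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:transfer}]
Let $\Phi(c)$ say that, for every admissible $u$ over the algebraic closure, $X_{c,u}$ has dimension at most $d$ in case (a), or has dimension $d$ and one top component in case (b). By Claim~\ref{cl:count}, it suffices to prove $\Phi(c^*)$.

By Claim~\ref{cl:definable} and Fact~\ref{fact:QE}, $\Phi$ is a Boolean combination of equations over $\F_2$ of degree at most $T_0(\ell)$, with $T_0$ elementary. If $m\ge(T_0(\ell)+1)^\ell$, then $\Delta>T_0(\ell)$, and no non-trivial equation among these holds at $c^*$. Therefore $\Phi(c^*)$ is equivalent to $\Phi(\gamma)$, where $\gamma$ is an $N$-tuple algebraically independent over $\F_2$.

Suppose that $\Phi(\gamma)$ fails, and let $u$, algebraic over $\F_2(\gamma)$, witness this. Let $X_{\gamma,u}$ have dimension $d'$ and $j$ top components, with $j=0$ if it is empty. Choose equations for these components with coefficients algebraic over $\F_2(\gamma)$. Let $z$ be the tuple consisting of $\gamma$, $u$ and these coefficients. Dimension and irreducibility are FO conditions on the coefficients of equations. So one formula $\Psi$, true of $z$, says that the parameter is admissible, that the fibre has dimension $d'$, and that the given equations define exactly its $j$ distinct top components.

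Let $Z$ be the zero set of all polynomials over $\F_2$ that vanish at $z$. It has dimension $N$, since $z$ is algebraic over $\gamma$. By quantifier elimination, there is a polynomial $g$ over $\F_2$ with $g(z)\ne0$ such that $\Psi$ holds on $Z^\circ=Z\cap\{g\ne0\}$. Each coordinate of $z$ is a root of a non-zero polynomial over $\F_2[\gamma]$. After multiplying $g$ by the leading coefficients of these polynomials, the projection of $Z^\circ$ to the coefficient space is at most $K$-to-one for some constant $K$.

Some $N$-dimensional irreducible component of $Z$ meets $Z^\circ$, and it is defined over a finite field $\F_{Q_0}$. By Facts~\ref{fact:bezout} and~\ref{fact:LW}, $|Z^\circ(\F_Q)|\ge Q^N/2$ for all large powers $Q$ of $Q_0$. Hence, for a proportion at least $1/(2K)$ of the vectors $c\in\F_Q^N$, there is an admissible $u'\in\F_Q^L$ for which $X_{c,u'}$ has dimension $d'$ and $j$ top components, all defined over $\F_Q$. By Claim~\ref{cl:count}, this fibre has $(j+o(1))Q^{d'}$ rational points, and it has none if $j=0$.

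In case (a) we have $d'\ge d+1$ and $j\ge1$. In case (b) we have $(d',j)\ne(d,1)$. Either way, the hypothesis fails with probability at least $1/(2K)$ for infinitely many $Q$, a contradiction.
\end{proof}

\section{Explicit sparse graphs}\label{sec:sparse}

\subsection{Main results}

\begin{definition}[The graph $\Gamma(n,p)$]\label{def:gamma}
For $n\ge2$ and $1/n\le p<1$, put
\[
b=\log^*n,\qquad m=\lceil(\log n)/b\rceil,\qquad q=2^m.
\]
Let $a$ be the least integer with $pq^a\ge q$, and let $h=\lfloor pq^a\rfloor$. Identify $\F_q$ with $[q]$ using the basis $1,\theta,\dots,\theta^{m-1}$. Identify $\F_q^k$ with $[q^k]$, the first coordinate being the most significant digit. In particular, $[n]\subseteq\F_q^b$.

Let $P_c:\F_q^b\times\F_q^b\to\F_q^a$ be the polynomial map of degree at most $b^3$ whose $N=a\binom{b^3+2b}{2b}$ coefficients, in a fixed order, form the vector $c$. Put $F_c(x,y)=P_c(x,y)+P_c(y,x)$. The graph $\Gamma(n,p)$ has vertex set $[n]$, and distinct $x,y$ are adjacent if and only if
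\[
F_{c^*}(x,y)<h.
\]
\end{definition}

We have $2\le a\le b+1$, and so $N=2^{O(b\log b)}=O(\log n)$. An irreducible polynomial of degree $m$ over $\F_2$ can be found deterministically in time $m^{O(1)}$~\cite{Shoup}. Hence, for rational $p$, adjacency is decidable in time polynomial in $\log n$ and the bit length of $p$. The algorithm does not need to know $\alpha$.

\begin{theorem}[Explicit graphs imitate all terms]\label{th:main}
Let $\alpha\in(0,1)$ be irrational, let $p=n^{-\alpha+o(1)}$, and let $\Gamma_n=\Gamma(n,p)$. For every closed term $\tau$ and every $\varepsilon>0$, w.h.p.
\[
|\tau(\G_n)-\tau(\Gamma_n)|\le\varepsilon\,\tau(\Gamma_n).
\]
\end{theorem}

Applying this to truth values, with $\varepsilon=1/2$, gives the analogue of the theorem on Paley graphs.

\begin{corollary}\label{cor:FO}
An FO sentence holds in $\Gamma_n$ for all large $n$ if and only if it holds w.h.p.\ in $\G_n$.
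\end{corollary}

If $\alpha$ is computable, then running an approximation algorithm for $\log n$ steps produces a rational $p=n^{-\alpha+o(1)}$. So in this case the sequence $\Gamma_n$ is explicit with $n$ as its only input.

\paragraph{Applications.} Following~\cite{BKN}, an \emph{$(n,k,t,s)$-threshold graph} is a bipartite graph with two parts of size $n$, in which every $k$ vertices of the first part have at least $t$ common neighbours and every $k+1$ of them have at most $s$.

\begin{corollary}\label{cor:threshold}
For every $k\ge1$ and all large $n$, there are explicit threshold graphs with $t=n^{1/(3k+1)}$ and $s=(k+1)(2k+1)$.
\end{corollary}

\begin{proof}
Take $\alpha=1/(k+5^{-1/2})$, so that $\frac{2}{2k+1}<\alpha<\frac{3}{3k+1}$. The sequence $\Gamma_n$ is typical by Lemma~\ref{lem:explicit} below. By (T2), every $k$ vertices have $n^{1-k\alpha+o(1)}\ge t$ common neighbours. By (T1), there is no $K_{k+1,s}$, since $\delta(K_{k+1,s})<k+1-s/(2k+1)=0$. Take the bipartite double cover of $\Gamma_n$.
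\end{proof}

\paragraph{Proof strategy.} We show that $\Gamma_n$ and $\G_n$ are both typical, and that terms cannot distinguish typical sequences. For $\Gamma_n$ there is an obstacle: algebraic conditions give only rational exponents, while neither $[n]$ nor $[h]$ is an algebraic set. We therefore treat the first digit of each new vertex, and the value of $F_c$ on each new edge, as \emph{parameters}. Theorem~\ref{th:transfer} controls all values of the parameters, so we can then sum over those that we want. This changes the exponent by $o(1)$, which is harmless because $\alpha$ is irrational.

\subsection{Proof of Theorem~\ref{th:main}}

\begin{definition}[Closed embeddings]
A set $C\subseteq V(G)$ is \emph{$s$-closed} if $\delta(Y/C)>0$ whenever $C\subsetneq Y$ and $|Y\setminus C|\le s$. An \emph{$s$-closed embedding} of a graph into $G$ is an isomorphism onto an induced subgraph whose vertex set is $s$-closed.
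\end{definition}

\begin{lemma}[The explicit graphs are typical]\label{lem:explicit}
The sequence $\Gamma_n$ is typical.
\end{lemma}

\begin{lemma}[Random graphs are typical]\label{lem:random}
There are sets $\mathcal E_n$ of graphs on $[n]$ such that w.h.p.\ $\G_n\in\mathcal E_n$, and every sequence $G_n\in\mathcal E_n$ is typical.
\end{lemma}

\begin{lemma}[Term approximation]\label{lem:terms}
For every term $\tau(\overline x)$ there is $s\ge1$ with the following property. For every finite graph $C$ and every assignment $\overline x$ of its vertices to the free variables, there are numbers $\varphi_n^\tau(C,\overline x)\ge0$ such that, in every typical sequence $G_n$,
\[
\tau(\iota(\overline x))\sim\varphi_n^\tau(C,\overline x)
\]
uniformly over the $s$-closed embeddings $\iota$ of $C$ into $G_n$.
\end{lemma}

We deduce the theorem before proving the lemmas.

\begin{proof}[Proof of Theorem~\ref{th:main}]
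By (T1), the empty set is $s$-closed in all but finitely many members of a typical sequence. So Lemma~\ref{lem:terms} gives numbers $\varphi_n$ with $\tau(G_n)\sim\varphi_n$ for every typical sequence. By Lemma~\ref{lem:explicit}, $\tau(\Gamma_n)\sim\varphi_n$. Suppose that, for infinitely many $n$, some $G_n\in\mathcal E_n$ violates the required inequality. These graphs belong to a typical sequence by Lemma~\ref{lem:random}, and this contradicts $\tau(G_n)\sim\varphi_n\sim\tau(\Gamma_n)$.
\end{proof}

The first two lemmas use the same estimate.

\begin{lemma}[Tail bound]\label{lem:tail}
For every rooted graph $(A,B)$, with $v$ new vertices and $e$ new edges, and every $k\ge1$, there is $K$ such that the following holds. Let $(Z_f)$ be identically distributed random variables, indexed by the unordered pairs in a finite set $V$, any $2ke$ of which are independent. Fix
\begin{itemize}
\item an injection $\iota:A\to V$;
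\item a set $W_y\subseteq V$ of size $M$ for every new vertex $y$;
\item a set $R_\xi$ with $\PP(Z_f\in R_\xi)=\rho>0$ for every new edge $\xi$.
\end{itemize}
Let $X$ count the injections $\kappa:V(B)\to V$ that agree with $\iota$ and satisfy $\kappa(y)\in W_y$ and $Z_{\kappa(\xi)}\in R_\xi$ for all new $y$ and $\xi$. Put $\mu=M^v\rho^e$. Suppose that
\[
1\le\Lambda\le M^{|S\setminus A|}\rho^{\,e(S)-e(A)}\quad\text{for all }A\subsetneq S\subseteq V(B).
\]
Then $\PP(|X-\mu|>\eta\mu)\le K(\eta^2\Lambda)^{-k}$ for all $\eta\ge K/M$.
\end{lemma}

\begin{proof}
We have $\EE X=\mu(1+O(1/M))$. By Markov's inequality, it suffices to prove that $\EE(X-\EE X)^{2k}=O(\mu^{2k}\Lambda^{-k})$.

Expand this moment as a sum, over $2k$-tuples of injections $\kappa_j$, of $\EE\prod_j(I_j-\rho^e)$, where $I_j$ indicates that $\kappa_j$ satisfies the edge conditions. Each summand involves at most $2ke$ of the variables. It vanishes if some $\kappa_j$ shares no image of a new vertex with the others. In any case, expanding the product bounds its absolute value by $4^k\rho^{E}$, where $E$ is the number of distinct images of new edges.

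In a non-vanishing tuple, the overlap graph on the $2k$ injections has no isolated vertex, so it has at most $k$ components. After a permutation, which costs a factor $(2k)!$, at least $k$ injections share the image of a new vertex with an earlier one.

Given $\kappa_1,\dots,\kappa_{j-1}$, let $S$ consist of $A$ and the vertices that $\kappa_j$ maps into the earlier images. For a given $S$, there are $O(M^{v-|S\setminus A|})$ choices of $\kappa_j$, and each increases $E$ by at least $e-(e(S)-e(A))$. So summing over $\kappa_j$ contributes a factor $O(\mu)$ in general, and $O(\mu/\Lambda)$ when $S\ne A$. Multiplying these factors gives the bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:random}]
If $\delta(H)<0$, the expected number of copies of $H$ in $\G_n$ tends to $0$. For a sparse $(A,B)$, apply Lemma~\ref{lem:tail} to the edge indicators with $M=n$, $\rho=p$, $\Lambda=n^{\beta}$ and $\eta=n^{-\beta/4}$, where $\beta>0$ is a small constant. Since $k$ is arbitrary, a union bound covers all injections of $A$.

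Thus each of the countably many requirements in (T1) and (T2) holds w.h.p., with these error terms. Let $\mathcal E_n$ consist of the graphs satisfying the first $j(n)$ requirements, where $j(n)\to\infty$ sufficiently slowly.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:explicit}]
The definitions give
\[
n\le q^b<2^bn,\qquad q\le h<q^2,\qquad a-2<\frac{\log(1/p)}{m}\le a-1.
\]
Since $b\to\infty$ and $m\sim(\log n)/b$, it follows that
\begin{equation}\label{eq:params}
a=(\alpha+o(1))b,\qquad h\sim pq^a,\qquad n/q^{b-1}>q/2^b\to\infty.
\end{equation}

Below we fix a graph or a rooted graph and define a family that depends on it and on $a,b$. For large $n$ this family has size at most $2^{b^2}$. Any elementary function of $\log^*n$ is eventually less than $\log\log n$, so $m\ge T(2^{b^2})$ for large $n$, and Theorem~\ref{th:transfer} applies. To verify its hypothesis we keep $a,b$ fixed and let $Q\to\infty$. By interpolation, the values of $F_{\mathbf c}$ on any $b^3/2$ distinct unordered pairs are independent and uniform in $\F_Q^a$.

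\paragraph{Dense subgraphs.} Let $H$ have $v$ vertices and $e$ edges, with $v<\alpha e$. Consider the family with no parameters whose unknowns are distinct images, in $b$-space, of the vertices of $H$. Its equations say that the first $a-2$ coordinates of $F_c$ vanish on every edge.

The expected number of $\F_Q$-points of the random fibre is at most $Q^{bv-(a-2)e}$. By~\eqref{eq:params}, the exponent is negative for large $n$, so w.h.p.\ there are no such points. By Theorem~\ref{th:transfer}(a) with $d=-1$, the fibre at $c^*$ is empty. Since $h<q^2$, a copy of $H$ in $\Gamma_n$ would be a point of this fibre. This proves (T1).

\paragraph{Sparse extensions.} Let $(A,B)$ be sparse, with $v$ new vertices and $e$ new edges. Define a family as follows.
\begin{itemize}
\item The parameters are the images of the roots, the first coordinate $w_y$ of the image of each new vertex $y$, and an $a$-tuple $z_\xi$ for each new edge $\xi$. They are admissible if the images of the roots are distinct.
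\item The unknowns are the other $b-1$ coordinates of the image of each new vertex.
\item The fibre consists of those choices for which all images are distinct and $F_c$ equals $z_\xi$ on the image of each new edge $\xi$.
\end{itemize}
There are $L=O(b)$ parameter coordinates, so $L<b^2$ for large $n$. By~\eqref{eq:params}, for large $n$ and all $A\subsetneq S\subseteq V(B)$,
\[
(b-1)|S\setminus A|-a\,(e(S)-e(A))=(\delta(S/A)+o(1))\,b\ge1.
\]
In particular, $d=(b-1)v-ae\ge1$.

Apply Lemma~\ref{lem:tail} to the values of $F_{\mathbf c}$, with
\[
W_y=\{w_y\}\times\F_Q^{b-1},\quad R_\xi=\{z_\xi\},\quad\rho=Q^{-a},\quad\Lambda=Q,\quad\eta=\tfrac12,\quad k=b^2.
\]
There is enough independence, since $2b^2e\le b^3/2$ for large $n$. For each admissible parameter, the number of $\F_Q$-points of the fibre lies in $[\frac12Q^d,\frac32Q^d]$, except with probability $O(Q^{-b^2})$. As $L<b^2$, a union bound gives the hypothesis of Theorem~\ref{th:transfer}(b). Hence every admissible fibre at $c^*$ has $(1\pm q^{-1/3})q^d$ points over $\F_q$.

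Let $I^-=[\lfloor n/q^{b-1}\rfloor]$ and $I^+=[\lceil n/q^{b-1}\rceil]$, so that
\[
I^-\times\F_q^{b-1}\subseteq[n]\subseteq I^+\times\F_q^{b-1}.
\]
Fix an injection $A\to[n]$. Summing the fibre sizes over all $z_\xi\in[h]$ and all $w_y\in I^-$ gives a lower bound on its number of extensions in $\Gamma_n$. Summing over $w_y\in I^+$ instead gives an upper bound. By~\eqref{eq:params}, both bounds equal
\[
(1+o(1))\,(n/q^{b-1})^v\,(pq^a)^e\,q^{(b-1)v-ae}=(1+o(1))\,n^vp^e,
\]
uniformly over the injections. This proves (T2).
\end{proof}

For the last lemma we need closures.

\begin{claim}[Closures]\label{cl:closure}
Let $t\ge1$.
\begin{itemize}
\item[(i)] Every $X\subseteq V(G)$ lies in a smallest $t$-closed set $\cl_t(X)$. If $X\subseteq Z$ and $Z$ is $t$-closed, then $\cl_t(X)$ is the same in $G$ and in the subgraph induced on $Z$.
\item[(ii)] There is $r=r(t,\alpha)$ such that $|\cl_t(C\cup\{y\})\setminus C|\le r$ whenever $C$ is $r$-closed and $y\notin C$.
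\end{itemize}
\end{claim}

\begin{proof}
Start from $X$. While the current set $U$ is not $t$-closed, replace it by an inclusion-minimal $Y\supsetneq U$ with $|Y\setminus U|\le t$ and $\delta(Y/U)<0$.

Every $t$-closed $Z\supseteq U$ contains $Y$. Otherwise minimality gives $\delta(Y\cap Z\,/\,U)\ge0$. Then~\eqref{eq:submod} gives $\delta(Y\cup Z\,/\,Z)\le\delta(Y\,/\,Y\cap Z)<0$, although $1\le|Y\setminus Z|\le t$. So the process ends at the smallest $t$-closed superset of $X$, and it can be run inside any $t$-closed superset. This proves (i).

Let $\beta$ be the least positive value of $\alpha e-v$ over integers $e\ge0$ and $1\le v\le t$. Put $r=1+t\lceil1/\beta\rceil$. After $i$ steps from $C\cup\{y\}$, the current set $U$ satisfies $|U\setminus C|\le1+it$ and $\delta(U/C)\le1-i\beta$. Since $C$ is $r$-closed, there are fewer than $\lceil1/\beta\rceil$ steps. This proves (ii).
\end{proof}

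\begin{proof}[Proof of Lemma~\ref{lem:terms}]
We use induction on the term.

\paragraph{Atomic terms.} Take $s=1$, and let $\varphi_n^\tau(C,\overline x)$ be the value of $\tau$ in $C$.

\paragraph{Connectives.} If $\tau=f(\tau_1,\dots,\tau_k)$, take the largest of the values of $s$ for the $\tau_i$, and put $\varphi_n^\tau=f(\varphi_n^{\tau_1},\dots,\varphi_n^{\tau_k})$. The definition of a connective gives the estimate along every sequence of embeddings, and hence uniformly.

\paragraph{Aggregates.} Suppose that $\tau(\overline x)$ is obtained by aggregating $\sigma(\overline x,y)$ over $y$, and that the lemma holds for $\sigma$ with the number $t$. Take $r$ from Claim~\ref{cl:closure} and put $s=r+t$.

Fix $C$. A \emph{type} is a pair $(B,y)$, up to isomorphisms fixing $C$ pointwise, such that:
\begin{itemize}
\item $B$ contains $C$ as an induced subgraph, and $(V(C),B)$ is sparse with at most $r$ new vertices;
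\item $y$ is a new vertex, and $\cl_t(V(C)\cup\{y\})=V(B)$ in $B$.
\end{itemize}
There are finitely many types. Write $\mu_B=\mu(V(C),B)$, and let $\mathrm{aut}(B,y)$ count the automorphisms of $B$ that fix $y$ and every vertex of $C$.

Fix an $s$-closed embedding of $C$ into $G_n$, and identify $C$ with its image. For a vertex $y'\notin C$, the graph induced on $\cl_t(C\cup\{y'\})$, with $y'$ distinguished, is a type. This follows from Claim~\ref{cl:closure} and the fact that $C$ is $s$-closed. By Claim~\ref{cl:closure}(i), the vertices of type $(B,y)$ are exactly the images of $y$ under the $t$-closed embeddings of $B$ that fix $C$. Each such vertex arises from exactly $\mathrm{aut}(B,y)$ embeddings.

We count these embeddings. By (T2), there are $(1+o(1))\mu_B$ extensions $\kappa$ of $C$ to $B$. Suppose that $\kappa$ is not a $t$-closed embedding. Then its image either contains an additional edge at a new vertex or is not $t$-closed. In both cases the image lies in a set $Y$ with
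\[
|Y\setminus C|\le s\qquad\text{and}\qquad\delta(Y/C)<\delta(B/C).
\]
The graph induced on $Y$ and rooted at $C$ is sparse, because $C$ is $s$-closed. There are finitely many possibilities for this rooted graph. By (T2), each occurs $n^{\delta(Y/C)+o(1)}=o(\mu_B)$ times, and each $Y$ contains the images of $O(1)$ maps $\kappa$. Therefore the number of vertices of type $(B,y)$ is
\[
(1+o(1))\,\mu_B/\mathrm{aut}(B,y),
\]
uniformly over the embeddings of $C$. In particular, every type occurs for large $n$.

By induction, $\sigma(\overline x,y')\sim\varphi_n^\sigma(B,\overline xy)$ uniformly over the vertices $y'$ of type $(B,y)$. Also $\sigma(\overline x,y')\sim\varphi_n^\sigma(C,\overline xy')$ for $y'\in C$, since $C$ is $t$-closed. All these quantities are non-negative. So for $\tau=\Sigma_y\sigma$ we may take
\[
\varphi_n^\tau(C,\overline x)=\sum_{y'\in C}\varphi_n^\sigma(C,\overline xy')+\sum_{(B,y)}\frac{\mu_B}{\mathrm{aut}(B,y)}\,\varphi_n^\sigma(B,\overline xy).
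\]
For $\Max_y\sigma$ and $\Min_y\sigma$, take the maximum and the minimum of the finitely many numbers $\varphi_n^\sigma(C,\overline xy')$ and $\varphi_n^\sigma(B,\overline xy)$.
\end{proof}

\section{Panchromatic graphs}\label{sec:pan}

Consider a bipartite graph in which one side has $n$ vertices and the other is split into $k$ colour classes of size $n$. A $k$-subset of the coloured side is \emph{panchromatic} if it uses every colour. Following~\cite{BKN}, the graph is \emph{$(n,k,t,s)$-panchromatic} if:
\begin{itemize}
\item every panchromatic set has at most $t$ common neighbours, and a proportion of them that is bounded away from zero as $n\to\infty$ have exactly $t$;
\item every other $k$-subset of the coloured side has at most $s$ common neighbours.
\end{itemize}

\begin{theorem}[Explicit panchromatic graphs]\label{th:pan}
For all integers $k,\lambda\ge2$ there are $t$ and $D$ such that explicit $(q^k,k,t,t/\lambda)$-panchromatic graphs exist for all large powers $q$ of $D$.
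\end{theorem}

\begin{proof}
We adapt the random construction of~\cite{BKN}. Put $r=2k^2$, let $D\ge\lambda r$ be a power of $2$, and put $t=D^k$. For $1\le i\le k$, let $P_i(a,y)$ be a polynomial in two $k$-tuples of variables, of degree at most $k$ in $a$ and at most $r$ in $y$. Let $c$ list the coefficients of all the $P_i$. The coloured vertices are the pairs $(i,a)$ with $a\in\F_q^k$. Such a vertex is adjacent to $y\in\F_q^k$ when
\[
f_{i,a}(y):=y_i^D+y_i+P_i(a,y)+P_i(0,y)=0.
\]
Our graph is the one with $c=c^*$.

Consider $j$ of these equations with distinct colours, and fix the coordinates of $y$ that belong to the other $k-j$ colours. There are then at most $D^j$ solutions. Indeed, as $r<D$, the quotient algebra is spanned by the monomials with all exponents below $D$. In particular, a panchromatic set has at most $t$ common neighbours.

\paragraph{Sets that miss a colour.} Fix a list of $k$ colours with $j<k$ distinct entries. Take the family whose parameters are $k$ distinct vertices of these colours and whose fibres are their sets of common zeros.

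Given the vertices, choose a leader in each colour used, taking the vertex with $a=0$ if it is present. The system is equivalent to the $j$ equations of the leaders together with $k-j$ equations $P_i(a,y)+P_i(a',y)=0$, where $(i,a')$ is the leader for $(i,a)$.

For random coefficients over $\F_Q$, condition on the polynomials $P_i(0,\cdot)$ and on those of the leaders. By interpolation, the remaining $k-j$ equations are given by independent uniform polynomials of degree at most $r$. The leaders have at most $D^jQ^{k-j}$ common zeros. Any $r+1$ of these satisfy the remaining equations with probability $Q^{-(k-j)(r+1)}$. So the number $X$ of common neighbours satisfies $\EE\binom{X}{r+1}\le D^{j(r+1)}$, and
\[
\PP(X>Q^{1/2})=O(Q^{-k^2-1/2}).
\]
There are at most $Q^{k^2}$ parameter values, so Theorem~\ref{th:transfer}(a) applies with $d=0$. Thus, for large $q$, all admissible fibres at $c^*$ are finite. By Fact~\ref{fact:bezout}, each has at most $D^jr^{k-j}\le D^{k-1}r\le t/\lambda$ points.

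\paragraph{Panchromatic sets.} Let $Y$ be the closed set of tuples $(a_1,\dots,a_k,y^1,\dots,y^t)$ with $f_{i,a_i}(y^l)=0$ for all $i$ and $l$. Since $\F_D\subseteq\F_q$, it has a rational point at which every $a_i$ is $0$ and the $y^l$ enumerate $\F_D^k$. At this point the Jacobian with respect to the $y^l$ is the identity. So exactly one component of $Y$ passes through the point, and it has dimension $k^2$. This component is fixed by Frobenius, has degree bounded independently of $q$, and is not contained in any of the sets $\{y^l=y^{l'}\}$ with $l\ne l'$.

By Facts~\ref{fact:bezout} and~\ref{fact:LW}, it has $(1-o(1))q^{k^2}$ rational points with distinct $y^l$. Each gives a panchromatic set with exactly $t$ common neighbours, and each such set arises at most $t!$ times. Their proportion is therefore at least $(1-o(1))/t!$.
\end{proof}

\section{Comparison with previous results}\label{sec:comparison}

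Bounded independence alone derandomises any \emph{fixed} finite list of instances of (T1) and (T2): one searches a sample space of polynomial size. However, the exponent of the running time grows with the list. Theorem~\ref{th:main} covers all instances with one algorithm that performs no search over graphs and runs in polylogarithmic time. In contrast with~\cite{NNT}, it covers every fixed quantifier depth at $p=n^{-\alpha}$.

For $p=n^{-\alpha}$ and relative Lipschitz connectives, \cite[Section 6]{BZ} shows that a closed term is either zero w.h.p.\ or concentrated around its expectation. Theorem~\ref{th:main} then gives $\tau(\Gamma_n)=0$ for large $n$ in the first case, and $\tau(\Gamma_n)\sim\EE\tau(\G_n)$ in the second.

Bukh, Karthik and Narayanan~\cite{BKN} sample $(n,k,n^{\Omega(1/k)},k^{O(k)})$-threshold graphs and $(n,k,t,t/\lambda)$-panchromatic graphs. Corollary~\ref{cor:threshold} and Theorem~\ref{th:pan} remove the randomness from both. The smaller value $s=O(k^2)$ in the corollary is inherited from the binomial random graph.

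\section{Discussion}\label{sec:discussion}

The convergence in Theorem~\ref{th:main} is very slow. Since $b=\log^*n$, our proof controls a given rooted graph only once $n$ exceeds a tower whose height depends on that graph. It would be interesting to find explicit graphs with the right extension counts for rooted graphs on $(\log n)^{\Omega(1)}$ vertices. This would need both a sharper description of the exceptional coefficient vectors and a more economical way of avoiding them.

Our results also say nothing about statistics of unbounded vertex sets. We do not know whether $\Gamma_n$ has independence number $n^{\alpha+o(1)}$, as $\G_n$ does, or whether its small sets expand as well as those of $\G_n$.

\end{document}
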